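\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\we}{{\textstyle\bigwedge}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Universal Furstenberg Theorem]{Universal Furstenberg Theorem on random matrix products and the supports of bifurcation currents}
\author{Claude}
\date{Autonomous unpublished manuscript}

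\begin{abstract}
We show that almost every sequence of letters in a finite alphabet is typical for all tuples of invertible matrices at once: whatever matrices are substituted for the letters, the upper growth rate of the product equals the Lyapunov exponent. This follows from a parametric Furstenberg Theorem for holomorphic families in $GL(d,\C)$ with any number $m$ of parameters, which assumes neither monotonicity nor irreducibility. The key fact is that at no parameter does an exponentially long product contain more than $m$ resonances. Conversely, $k$-fold resonances are generic on the support of the $k$-th power of the bifurcation current. We determine these supports and prove the conjecture of Deroin and Dujardin that, for group representations in $PSL(2,\C)$, all nonzero powers of the bifurcation current have the same support.
\end{abstract}

\maketitle

\section{Introduction}

The law of large numbers for products of random matrices is due to Furstenberg and Kesten \cite{FKe}, and the basic criterion for exponential growth is due to Furstenberg \cite{Fur}. The books \cite{BL,BQ} describe the theory that grew out of these two papers. We recall the starting point.

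\begin{theorem}\label{t.F}
Let $X_1,X_2,\dots$ be i.i.d.\ matrices in $GL(d,\C)$ such that $\log\|X_1^{\pm1}\|$ is integrable. There are numbers $\lambda_1\ge\dots\ge\lambda_d$, the Lyapunov exponents, such that almost surely
$$
\lim_{n\to\infty}\frac1n\log\|\we^p(X_n\cdots X_1)\|=\lambda_1+\dots+\lambda_p,\qquad p=1,\dots,d .
$$
If $X_1\in SL(2,\C)$ and the support of its law generates an unbounded group with no finite invariant set of lines, then $\lambda_1>0$.
\end{theorem}

The null set in this theorem depends on the matrices. In applications the matrices often depend on a parameter, such as the energy of a Schr\"odinger operator or a point of a character variety. One then has a single realization and uncountably many null sets, and Goldsheid \cite{Go} found that their union can have full measure. The upper bound on the growth does survive at all parameters, as shown by Craig and Simon \cite{CS}.

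Gorodetski and Kleptsyn \cite{GK} gave a precise description for one-parameter monotone families in $SL(2,\R)$ that satisfy Furstenberg's conditions and are not uniformly hyperbolic. Almost surely the upper growth rate equals $\lambda_1$ at every parameter. The lower growth rate is zero on a dense $G_\delta$ set, and it differs from $\lambda_1$ only on a set of Hausdorff dimension zero. Their method also proves Anderson localization; see \cite{DGK} for a later development. For Schr\"odinger operators on a strip, Goldsheid and Sodin proved regularity along a subsequence at every energy \cite{GS1}, and obtained fine bounds on the set of exceptional energies \cite{GS2}.

These works concern one parameter. In that case cancellations in a long product occur near isolated points, and independence prevents two of them from occurring at the same point. With several parameters cancellations occur along hypersurfaces, which do intersect. It is then conceivable that a suitable parameter slows the growth down at all times. We prove that this never happens, find how many cancellations can be combined, and locate parameters at which they are combined.

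\subsection{Two examples}\label{ss.ex}

\

{\bf Example 1.} Toss a coin to produce an infinite word in two letters. An opponent reads the whole word, then chooses $d$ and two matrices in $GL(d,\C)$ to substitute for the letters. By \cite{GK}, he can make the growth rate smaller than the Lyapunov exponent of his pair along a sequence of times. {\it Can he keep it below that exponent, by a fixed amount, at all large times?}

\smallskip

{\bf Example 2.} Let $g_n$ be the simple random walk on the free group with generators $x,y$. A non-elementary representation $\pi$ in $SL(2,\C)$ is determined up to conjugacy by the three traces of $\pi(x)$, $\pi(y)$, $\pi(xy)$. Having seen the trajectory, we look for $\pi$ such that the matrices $\pi(g_N),\pi(g_{2N}),\dots,\pi(g_{kN})$ all have norm $e^{o(N)}$ along a sequence of values of $N$. {\it For which $k$ is this possible, and for which representations?}

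\subsection{Universal and parametric versions of the Furstenberg Theorem}

The first question has a negative answer.

\begin{theorem}[Universal Furstenberg Theorem]\label{t.univ}
Let $\omega_1,\omega_2,\dots$ be i.i.d.\ random letters in $\{1,\dots,q\}$. Almost surely, for every $d$ and every $A=(A_1,\dots,A_q)\in GL(d,\C)^q$,
$$
\limsup_{n\to\infty}\frac1n\log\|A_{\omega_n}\cdots A_{\omega_1}\|=\lambda_1(A).
$$
Moreover, along a set of times of logarithmic density one, which depends on $\omega$ and $A$, the singular values of the product have growth rates $\lambda_1(A),\dots,\lambda_d(A)$.
\end{theorem}

Thus for a finite alphabet the upper limit is regular in every family, however the matrices depend on the parameter. We derive this from a statement about families.

Let $\omega_1,\omega_2,\dots$ be i.i.d.\ with values in a probability space $(\Omega,\mu)$. Let $\Lambda$ be a connected complex manifold of dimension $m\ge1$. Suppose that $A_a(\xi)\in GL(d,\C)$ is defined for $a\in\Lambda$ and $\xi\in\Omega$, and is measurable in $\xi$. Our standing assumptions are:
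\begin{itemize}
\item[(A1)] {\bf (Holomorphy)} The map $a\mapsto A_a(\xi)$ is holomorphic for every $\xi$.
\item[(A2)] {\bf (Local boundedness)} The norms $\|A_a(\xi)^{\pm1}\|$ are bounded on $K\times\Omega$ for every compact $K\subset\Lambda$.
\end{itemize}
For an interval of integers $I=(s,t]$ put
$$
T_{I,a}=A_a(\omega_t)\cdots A_a(\omega_{s+1}),\qquad T_{n,a}=T_{(0,n],a},\qquad \Gamma_p(a)=\lambda_1(a)+\dots+\lambda_p(a).
$$

\begin{defi}
The interval $I$ is \emph{$\eps$-resonant at $a$} if for some $p\in\{1,\dots,d\}$
$$
\bigl|\log\|\we^pT_{I,a}\|-\Gamma_p(a)|I|\bigr|>\eps|I| .
$$
We denote by $\mathcal N_\eps(a)$ the set of $n$ such that $(0,n]$ is $\eps$-resonant at $a$.
\end{defi}

Below, $\log^*N$ is the number of times the logarithm must be applied to bring $N$ below $1$.

\begin{theorem}[Parametric Furstenberg Theorem for holomorphic families]\label{t.param}
Under $(A1)$ and $(A2)$, the following holds almost surely.
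\begin{itemize}
\item {\bf (Regular upper limit)} For all $a\in\Lambda$ and all $p$,
$$\limsup_{n\to\infty}\frac1n\log\|\we^pT_{n,a}\|=\Gamma_p(a).$$
\item {\bf (Rare irregular scales)} For all $a\in\Lambda$ and $\eps>0$,
$$\sum_{n\in\mathcal N_\eps(a),\ n\le N}\frac1n=O(\log^*N)\qquad\text{as }N\to\infty .$$
\item {\bf (Hausdorff dimension)} The set $S_e$ of those $a$ for which some $\mathcal N_\eps(a)$ is infinite has $\dim_HS_e\le 2m-2$. If $\Lambda\subset\C^m$, then also $\dim_H(S_e\cap\R^m)\le m-1$.
\end{itemize}
\end{theorem}

\begin{remark}
A real-analytic family with $m$ real parameters is covered by complexification, provided that the extension is uniform in $\xi$. For an infinite alphabet we do use analyticity, whereas \cite{GK} treats monotone families of class $C^1$.
\end{remark}

\subsection{Exceptional parameters and bifurcation currents}

To locate the exceptional parameters we add an irreducibility assumption. A matrix is \emph{proximal} if it has only one eigenvalue of maximal modulus, counted with multiplicity.
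\begin{itemize}
\item[(A3)] {\bf (Furstenberg condition)} The alphabet $\Omega$ is countable, each letter has positive probability, and $d\ge2$. For every $a$, the semigroup generated by the matrices $A_a(\xi)$ contains a proximal matrix and preserves no finite union of nonzero proper subspaces of $\C^d$.
\end{itemize}
Then $\lambda_1$ is continuous and plurisubharmonic on $\Lambda$. The positive closed current
$$\Theta=dd^c\lambda_1$$
is the \emph{bifurcation current} of Deroin and Dujardin \cite{DD}, and its exterior powers $\Theta^k$, $1\le k\le m$, are well defined. For a Schr\"odinger cocycle, $\Theta$ is the density of states measure. A connection between bifurcation currents and exceptional parameters was anticipated in \cite{GK}.

For a finite word $w$ in the alphabet $\Omega$, let $w_a$ be the corresponding product of matrices. Put $\Theta_w=dd^c\log\rho(w_a)$, where $\rho$ is the spectral radius. For a family in $SL(2,\C)$, let $\cE_k$ be the set of parameters at which there are words $w_1,\dots,w_k$ whose traces lie in $[-2,2]$ and have linearly independent differentials.

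\begin{theorem}\label{t.supp}
Under $(A1)$--$(A3)$, for $1\le k\le m$,
$$
\supp\Theta^k=\overline{\bigcup_{w_1,\dots,w_k}\supp\,(\Theta_{w_1}\wedge\dots\wedge\Theta_{w_k})} .
$$
For a family in $SL(2,\C)$, this set is $\overline{\cE_k}$.
\end{theorem}

The case $k=1$ is due to Deroin and Dujardin \cite{DD} for group representations in $PSL(2,\C)$; see \cite{MB} for higher rank. In that setting $\supp\Theta$ is the bifurcation locus in the sense of Sullivan \cite{Su}. For rational maps, the higher bifurcation currents are related to neutral cycles in a similar way \cite{BB}, and their supports in general decrease strictly with $k$. Deroin and Dujardin conjectured that on character varieties the supports all coincide; see the open questions in \cite{DD} and the survey \cite{Du}. We prove this.

\begin{theorem}\label{t.DD}
Consider a family in $SL(2,\C)$ satisfying $(A1)$--$(A3)$. Suppose that for each letter $\xi$ there is a word $w$ with $w_a=\pm A_a(\xi)^{-1}$ for all $a$. Let $r$ be the largest number of trace functions $\tr w_a$ whose differentials are linearly independent at some point. Then
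$$\supp\Theta=\supp\Theta^2=\dots=\supp\Theta^r,$$
and $\Theta^k=0$ for $k>r$.
\end{theorem}

The statement is local, so it applies to representations in $PSL(2,\C)$. On a character variety $r$ is the dimension. The theorem also holds under the exponential moment condition of \cite{DD} in place of $(A2)$; see Remark \ref{r.mom}.

We return to a fixed realization. The following quantity detects $k$ consecutive resonances:
$$
\lambda^{(k)}(a)=\liminf_{N\to\infty}\ \max_{1\le i\le k}\ \frac1N\log\|T_{((i-1)N,\,iN],a}\| .
$$
For $k=1$ it is the lower growth rate.

\begin{theorem}\label{t.res}
Under $(A1)$--$(A3)$, the following holds almost surely.
\begin{itemize}
\item {\bf (Stability)} For all $a\notin\supp\Theta$ we have $\frac1n\log\|T_{n,a}\|\to\lambda_1(a)$.
\item {\bf (Multiple resonances)} For $1\le k\le m$ we have $\lambda^{(k)}<\lambda_1$ on a residual subset of $\supp\Theta^k$. On the other hand, $\lambda^{(m+1)}=\lambda_1$ everywhere on $\Lambda$.
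\item {\bf ($G_\delta$-vanishing)} For a family in $SL(2,\C)$ and $1\le k\le m$, we have $\lambda^{(k)}=0$ on a residual subset of $\supp\Theta^k$.
\end{itemize}
\end{theorem}

In particular, the closure of $\{\lambda^{(1)}<\lambda_1\}$ is almost surely $\supp\Theta$. In Example~2 one can choose representatives locally holomorphically in the three traces, so that $m=r=3$. Hence $k=3$ is achieved by a residual set of representations in the bifurcation locus, and $k=4$ is achieved by none.

\begin{remark}
Two questions remain open here. We do not locate the exceptional set within a general real family. For general semigroups and $1<k\le m$, we do not know whether $\lambda^{(k)}=\lambda_1$ at every point outside $\supp\Theta^k$.
\end{remark}

\subsection{Properties of finite matrix products}

The result behind Theorem \ref{t.param} says that each resonance uses up one parameter.

\begin{theorem}\label{t.finite}
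Under $(A1)$ and $(A2)$, almost surely, for every $a\in\Lambda$ and $\eps>0$ there are $c>0$ and $n_0$ with the following property. If $n\ge n_0$, then $[1,e^{cn}]$ does not contain $m+1$ pairwise disjoint intervals of length at least $n$ that are all $\eps$-resonant at $a$.
\end{theorem}

Example 2 shows that $m+1$ cannot be replaced by $m$. The proof needs no transversality and no large deviation bound that is uniform in the parameter. This is why it reaches reducible tuples and multiple exponents.

\subsection{Structure of the paper}

Section \ref{s.upper} contains the upper bound and two preliminary estimates. Section \ref{s.param} derives Theorems \ref{t.univ} and \ref{t.param} from Theorem \ref{t.finite}, which is proved in Section \ref{s.finite} by counting linearly independent polynomials. In Section \ref{s.bif} a martingale argument gives Theorem \ref{t.supp}, and we deduce Theorem \ref{t.DD}. Section \ref{s.res} combines these results to prove Theorem \ref{t.res}.

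\section{Upper bound and large deviations}\label{s.upper}

We begin with two standard estimates.

\begin{lemma}\label{l.ld}
Let $a\in\Lambda$ and $1\le p\le d$. If $t>\Gamma_p(a)$, there are a neighborhood $U$ of $a$ and $j\in\N$ such that
\begin{equation}\label{e.up}
\Prob\Bigl(\sup_{b\in U}\|\we^pT_{n,b}\|>e^{tn}\Bigr)\le je^{-n/j}\quad\text{for all }n .
\end{equation}
If $t<\Gamma_p(a)$, there is $j\in\N$ such that
\begin{equation}\label{e.low}
\Prob\bigl(\|\we^pT_{n,a}\|<e^{tn}\bigr)\le je^{-n/j}\quad\text{for all }n .
\end{equation}
\end{lemma}

\begin{proof}
Replacing $A$ by $\we^pA$, we may take $p=1$. If $t>\lambda_1(a)$, choose $l$ with $\E\log\|T_{l,a}\|<tl$. By dominated convergence, $\E\sup_U\log\|T_{l,b}\|<tl$ for a small neighborhood $U$. Split the product into blocks of length $l$ and apply Hoeffding's inequality. This gives \eqref{e.up}.

For \eqref{e.low}, regard the matrices as real and take a composition series of invariant subspaces. We use two results of Furstenberg and Kifer \cite{FKi}. First, $\lambda_1$ is the top exponent of one of the irreducible subquotients. Second, on an irreducible space every stationary measure has exponent $\lambda_1$, so that $\frac1n\E\log|T_{n,a}v|\to\lambda_1$ uniformly in unit vectors $v$.

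The norm of the product is at least its norm on this subquotient. Choose $l$ and $t'>t$ such that $\E\log|T_{l,a}v|\ge t'l$ for all unit $v$ in the subquotient. The increments of the sequence $\log|T_{il,a}v|$, $i\ge0$, are bounded and have conditional expectations at least $t'l$. Azuma's inequality gives \eqref{e.low}.
\end{proof}

The next statement is a version of the upper bounds in \cite{CS,GK}.

\begin{prop}\label{p.upper}
Almost surely, for every $a$, $p$ and $t>\Gamma_p(a)$ there is $c>0$ such that, for all large $n$, every interval $I\subset[1,e^{cn}]$ with $|I|\ge n$ satisfies $\|\we^pT_{I,a}\|\le e^{t|I|}$.
\end{prop}

\begin{proof}
Consider the quadruples $(U,p,t,j)$ satisfying \eqref{e.up}, with $U$ in a countable base of the topology and $t$ rational. For each of them put $c=1/(3j)$. There are at most $e^{2cn}$ intervals to consider, so the bound fails for some interval and some point of $U$ with probability at most $je^{-cn}$. Apply the Borel--Cantelli lemma. By Lemma \ref{l.ld}, these countably many quadruples cover all cases.
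\end{proof}

We call $P\subset\Lambda$ a \emph{unit polydisc} if it is the open unit polydisc of a chart whose range contains the closed polydisc of radius $3$. Countably many unit polydiscs cover $\Lambda$.

\begin{lemma}\label{l.taylor}
For each unit polydisc $P$ there is $D_0\in\N$ such that, for all $I$ and $p$, the Taylor polynomial $F_{I,p}$ of degree $D_0|I|$ of the map $a\mapsto\we^pT_{I,a}$ satisfies
$$\tfrac12\|\we^pT_{I,a}\|\le\|F_{I,p}(a)\|\le2\|\we^pT_{I,a}\|,\qquad a\in P .$$
\end{lemma}

\begin{proof}
By $(A2)$ there is $M\ge1$ with $M^{-|I|}\le\|\we^pT_{I,a}\|\le M^{|I|}$ on the polydisc of radius $3$. By Cauchy's estimate, the homogeneous term of degree $l$ has norm at most $M^{|I|}3^{-l}$ on $P$. For $D_0$ large, the remainder is at most $\frac12M^{-|I|}$.
\end{proof}

\section{Proof of the parametric Furstenberg Theorem}\label{s.param}

In this section we assume Theorem \ref{t.finite}.

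\begin{proof}[Proof of Theorem \ref{t.param}]
{\bf Rare irregular scales.} Fix $a$ and $\eps$. Let $M$ bound $\|A_a(\xi)^{\pm1}\|$, and let $K\ge2$ be an integer with $2d\log M\le K\eps/2$. Removing $s$ factors from a product changes $\log\|\we^pT_{I,a}\|-\Gamma_p(a)|I|$ by at most $2ds\log M$. Therefore, if $t\in\mathcal N_\eps(a)$ and $t\ge Ks$, then $(s,t]$ is $\eps/2$-resonant.

Take $c$ from Theorem \ref{t.finite} for $\eps/2$, and let $n$ be large. Put $t_0=n$, and let $t_{i+1}$ be the least element of $\mathcal N_\eps(a)$ that is at least $Kt_i$, if there is one. The intervals $(t_i,t_{i+1}]$ are disjoint, $\eps/2$-resonant and of length at least $n$. So at most $m$ of the numbers $t_1,t_2,\dots$ lie in $[1,e^{cn}]$. Thus $\mathcal N_\eps(a)\cap[Kn,e^{cn}]$ is covered by $m$ intervals of the form $[t,Kt)$, and it contributes at most $m(1+\log K)$ to the sum.

Now iterate the map $n\mapsto\lfloor e^{cn}/K\rfloor$. Apart from a fixed initial segment, $[1,N]$ is covered by $O(\log^*N)$ windows $[Kn,e^{cn}]$. The claim follows.

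\smallskip
{\bf Regular upper limit.} Proposition \ref{p.upper} shows that the upper limit is at most $\Gamma_p(a)$. By the previous step, every $\mathcal N_\eps(a)$ has infinite complement. Hence equality holds.

\smallskip
{\bf Hausdorff dimension.} Fix a unit polydisc $P$, an index $p$, rational numbers $t$ and $\eps>0$, and $j\in\N$. Fix also a ball $U\subset P$, with rational center and radius, for which \eqref{e.up} holds with $t+2\eps$ in place of $t$. Let $\cA$ be the set of points of the concentric ball of half the radius at which \eqref{e.low} holds. Put
$$\cA_n=\{a\in\cA:\ \|\we^pT_{n,a}\|<e^{(t-7\eps)n}\}.$$
By Proposition \ref{p.upper}, each $a\in S_e$ has $\liminf\frac1n\log\|\we^pT_{n,a}\|<\Gamma_p(a)-8\eps$ for some $p$ and $\eps$. Taking $t\in(\Gamma_p(a)-\eps,\Gamma_p(a))$, we see from Lemma \ref{l.ld} that $S_e$ is covered by countably many sets of the form $\limsup_n\cA_n$.

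Let $\delta_n=e^{-n/(4mj)}$, and choose a non-random $\delta_n$-net in $\cA$ with $O(e^{n/(2j)})$ points. By Borel--Cantelli, almost surely for large $n$ we have $\|\we^pT_{n,b}\|\ge e^{tn}$ at all points $b$ of the net, and $\|\we^pT_{n,\cdot}\|\le e^{(t+2\eps)n}$ on $U$.

Let $a\in\cA_n$, and let $b$ be a net point with $|a-b|\le\delta_n$. For some constant $C$, one of the entries $f$ of $F_{(0,n],p}$ satisfies
$$
|f(b)|\ge C^{-1}e^{tn},\qquad |f(a)|\le2e^{(t-7\eps)n},\qquad \sup_U|f|\le2e^{(t+2\eps)n}.
$$
Consider the disc of radius $2\delta_n$ about $b$ in the complex line through $a$ and $b$. If $f$ had no zero there, $u=\log(2e^{(t+2\eps)n}/|f|)$ would be a nonnegative harmonic function on the disc. Harnack's inequality would give $9\eps n\le u(a)\le3u(b)\le6\eps n+O(1)$, which is false for large $n$. So $\cA_n$ lies within $3\delta_n$ of the zero sets of boundedly many nonzero complex polynomials of degree $O(n)$.

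By Wongkew's theorem \cite{Wo}, the part in a fixed ball of a real algebraic subset of $\R^l$ of dimension at most $s$, defined in degree $D$, is covered by $O(D^l\delta^{-s})$ balls of radius $\delta$. Hence $\cA_n$ is covered by $O(n^{2m}\delta_n^{2-2m})$ balls of radius $4\delta_n$. Since $\delta_n$ decays exponentially, $\dim_H\limsup\cA_n\le2m-2$.

For real parameters use affine charts, and choose the net in $\cA\cap\R^m$. The segment $[a,b]$ then meets the set $\{x\in\R^m:|f(x)|^2=e^{2(t-\eps)n}\}$, which is a proper algebraic subset of $\R^m$. The same covering argument gives the bound $m-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.univ}]
Apply Theorem \ref{t.param} to $\Lambda=GL(d,\C)^q$ for each $d$. Every $\mathcal N_\eps(A)$ has logarithmic density zero. A diagonal argument in $\eps$ gives a set of logarithmic density one along which $\frac1n\log\|\we^pT_{n,A}\|\to\Gamma_p(A)$ for all $p$. The $p$-th singular value of $T$ equals $\|\we^pT\|/\|\we^{p-1}T\|$.
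\end{proof}

\section{On finite products of random matrices}\label{s.finite}

\subsection{Key proposition and its idea}

We want to show that $m+1$ independent random polynomials in $m$ variables are unlikely to be small at a common point. We know only that each of them is unlikely to be small at any given point.

Take $N$ independent copies of each polynomial. If common small values were likely, a sizeable fraction of the $N^{m+1}$ tuples of copies would have one. Each such tuple produces a polynomial of degree $O(N)$, and these polynomials turn out to be linearly independent. But they lie in a space of dimension $O(N^m)$.

The independence argument is an approximate form of the bound on zero-patterns of R\'onyai, Babai and Ganapathy \cite{RBG}. The use of extra copies goes back to Vapnik and Chervonenkis \cite{VC}. Degree bounds have been used to eliminate resonances since the work of Bourgain and Goldstein \cite{BG}, and to exclude representations of random groups in \cite{KL}.

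\begin{prop}[Elimination]\label{p.elim}
Let $f_0,\dots,f_m$ be independent random polynomials on $\C^m$ of degree at most $D$, where $D\ge1$. Let $\cA\subset\C^m$ and $0<\eta<1$. Suppose that $\Prob(|f_i(a)|<1)\le\eta$ for all $i$ and all $a\in\cA$. Then
$$
\Prob\bigl(\exists a\in\cA:\ |f_i(a)|<\eta\ \text{ for all }i\bigr)\le C_mD^m\eta,
$$
where $C_m=8(m+1)(m+2)^m$.
\end{prop}

\begin{proof}
The event does not change if $\cA$ is replaced by a countable dense subset, so we assume that $\cA$ is countable and enumerate it. Denote the probability of the event by $\pi$. Put $N=\lfloor1/(2(m+1)\eta)\rfloor$. If $N=0$, the bound is trivial. Otherwise $N\ge1/(4(m+1)\eta)$.

Let $f_{i,l}$, for $0\le i\le m$ and $1\le l\le N$, be independent, with $f_{i,l}$ distributed as $f_i$. For $\alpha=(\alpha_0,\dots,\alpha_m)\in\{1,\dots,N\}^{m+1}$, let $a_\alpha$ be the first point of $\cA$, if any, at which $|f_{i,\alpha_i}|<\eta$ for all $i$. Call $\alpha$ \emph{marked} if $a_\alpha$ exists and
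$$|f_{i,l}(a_\alpha)|\ge1\qquad\text{for all $i$ and all } l\ne\alpha_i .$$
The point $a_\alpha$ is independent of the polynomials $f_{i,l}$ with $l\ne\alpha_i$. Therefore
\begin{equation}\label{e.marked}
\Prob(\alpha\text{ is marked})\ge\pi\bigl(1-(m+1)N\eta\bigr)\ge\pi/2 .
\end{equation}

Put $g_\alpha=\prod_i\prod_{l\ne\alpha_i}f_{i,l}$. If $\alpha$ is marked, then $g_\alpha(a_\alpha)\ne0$, and for every $\beta$
$$
\left|\frac{g_\beta(a_\alpha)}{g_\alpha(a_\alpha)}\right|=\prod_{i:\ \beta_i\ne\alpha_i}\left|\frac{f_{i,\alpha_i}(a_\alpha)}{f_{i,\beta_i}(a_\alpha)}\right|\le\eta^{\#\{i:\ \beta_i\ne\alpha_i\}} .
$$
The sum of these ratios over $\beta\ne\alpha$ is at most $(1+N\eta)^{m+1}-1\le e^{1/2}-1<1$. Hence the matrix $(g_\beta(a_\alpha))$, indexed by marked $\alpha$ and $\beta$, is strictly diagonally dominant, and so invertible. Thus the polynomials $g_\beta$ with $\beta$ marked are linearly independent.

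Their degrees are at most $(m+1)ND$, so there are at most $((m+2)ND)^m$ of them. Taking expectations and using \eqref{e.marked}, we get $N^{m+1}\pi/2\le((m+2)ND)^m$. This is the required bound.
\end{proof}

\subsection{Proof of Theorem \ref{t.finite}}

Fix a unit polydisc $P$, rational numbers $t_1,\dots,t_d$ and $\eps>0$, and $j\in\N$. Let $\cA$ be the set of $a\in P$ at which \eqref{e.low} holds with $t=t_p$ for every $p$. Call an interval $I$ \emph{$p$-deficient at $a$} if
$$\|\we^pT_{I,a}\|<e^{(t_p-2\eps)|I|}.$$
Put $\kappa=\min(\eps,1/j)$ and $c=\kappa/(3m+3)$.

Fix disjoint intervals $I_0,\dots,I_m\subset[1,e^{cn}]$ of length at least $n$, and indices $p_0,\dots,p_m$. Let $R_i$ be uniformly distributed on the Hilbert--Schmidt unit sphere of $\mathrm{End}(\we^{p_i}\C^d)$. We take $R_0,\dots,R_m$ independent of each other and of $\omega$. For any fixed $X$ and $s>0$ we have
$$|\tr(R_iX)|\le C\|X\|,\qquad \Prob\bigl(|\tr(R_iX)|<s\|X\|\bigr)\le Cs .$$
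Here and below $C$ does not depend on $n$ or on the intervals. Define
$$
f_i(a)=e^{-(t_{p_i}-\eps)|I_i|}\tr\bigl(R_iF_{I_i,p_i}(a)\bigr).
$$
These are independent random polynomials of degree at most $D_0e^{cn}$. By Lemma \ref{l.taylor} and \eqref{e.low}, for every $a\in\cA$
$$\Prob(|f_i(a)|<1)\le je^{-n/j}+Ce^{-\eps n}.$$
If $I_i$ is $p_i$-deficient at $a$, then $|f_i(a)|<Ce^{-\eps n}$, whatever $R_i$ is.

Apply Proposition \ref{p.elim} with $\eta=Ce^{-\kappa n}$. The probability that some $a\in\cA$ makes every $I_i$ $p_i$-deficient is at most $Ce^{(mc-\kappa)n}$. There are at most $d^{m+1}e^{2(m+1)cn}$ choices of intervals and indices, so the total probability is at most $Ce^{-cn}$. By Borel--Cantelli, almost surely for large $n$ no $a\in\cA$ has $m+1$ disjoint deficient intervals of length at least $n$ in $[1,e^{cn}]$. This holds simultaneously for the countably many choices of $P,t_p,\eps,j$.

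Now let $a\in\Lambda$ and a rational $\eps>0$ be given. Choose $P\ni a$ and rational $t_p\in(\Gamma_p(a)-\eps,\Gamma_p(a))$. By Lemma \ref{l.ld}, $a\in\cA$ for some $j$. Decrease $c$ so that Proposition \ref{p.upper} excludes upward deviations. Then, for large $n$, every $3\eps$-resonant interval of length at least $n$ in $[1,e^{cn}]$ is $p$-deficient for some $p$. The theorem follows. \qed

\section{Supports of the bifurcation currents}\label{s.bif}

From now on we assume $(A1)$--$(A3)$. We use the following facts from \cite{BT} and \cite[Chapter III]{De}. If $u$ is continuous and plurisubharmonic and $S$ is a positive closed current, then $dd^cu\wedge S=dd^c(uS)$ is positive and closed. For such functions $u_i$, the product $dd^cu_1\wedge\dots\wedge dd^cu_k$ is symmetric, multilinear and continuous under locally uniform convergence. It puts no mass on proper analytic subsets. Its local mass is bounded in terms of the local suprema of the $|u_i|$, by the Chern--Levine--Nirenberg inequality.

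The function $\log\rho(w_a)$ is continuous and plurisubharmonic. It is pluriharmonic where $w_a$ is proximal, so $w_a$ is not proximal at any point of $\supp\Theta_w$.

\subsection{Two uniform estimates}

For each $a$, condition $(A3)$ has the following classical consequences \cite{BL,BQ}. We have $\lambda_1>\lambda_2$, and $\frac1n\E\log|T_{n,a}y|\to\lambda_1(a)$ uniformly in unit vectors $y$. There is a unique stationary measure $\nu_a$ on $\mathbb{CP}^{d-1}$, and it gives no mass to proper projective subspaces. Finally, $\lambda_1(a)=\int\varphi_a\,d\nu_a$, where $\varphi_a([y])=\E\log(|A_a(\omega_1)y|/|y|)$.

The next lemma goes back to Le Page \cite{LP}, and a version of it is used in \cite{DD}.

\begin{lemma}\label{l.G}
The function $\lambda_1$ is continuous. For each $a$ and $y\ne0$, the law of $[T_{n,a}y]$ tends to $\nu_a$. The limit
$$G(a,y)=\lim_{n\to\infty}\bigl(\E\log|T_{n,a}y|-n\lambda_1(a)\bigr)$$
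is locally uniform, and $G(a,y)-\log|y|$ is a continuous function on $\Lambda\times\mathbb{CP}^{d-1}$. Moreover,
\begin{equation}\label{e.G}
\E\,G(a,A_a(\omega_1)y)=G(a,y)+\lambda_1(a).
\end{equation}
\end{lemma}

\begin{proof}
For unit vectors put $\dist([x],[y])=|x\wedge y|$. A matrix $T$ multiplies this distance by at most $Q(T,x,y)=\|\we^2T\|/(|Tx||Ty|)$. Fix $a_0$. Since $\lambda_1(a_0)>\lambda_2(a_0)$, there is $l$ such that $\E\log Q(T_{l,a},x,y)\le-1$ for all $x,y$ and all $a$ near $a_0$. Expanding in $s$, we get $\E\,Q^s\le1-s/2$ for some small $s>0$. Iteration gives, with some $\theta<1$,
$$\E\dist([T_{n,a}x],[T_{n,a}y])^s\le C\theta^n .$$
Averaging over $[x]$ with respect to $\nu_a$ shows the convergence in law. The functions $\varphi_a$ are uniformly $s$-H\"older, so the same averaging gives
$$|\E\varphi_a([T_{n,a}y])-\lambda_1(a)|\le C\theta^n .$$
In particular $\lambda_1$ is continuous. The expression under the limit equals $\log|y|+\sum_{i<n}(\E\varphi_a([T_{i,a}y])-\lambda_1(a))$, and this series converges uniformly. Equation \eqref{e.G} follows from the definition of $G$.
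\end{proof}

We also need a locally uniform law of large numbers for the spectral radius; see \cite{BQ,AS} for a fixed parameter. For any $d\times d$ matrices $X,Y$,
\begin{equation}\label{e.trace}
\|XY\|\|YX\|\le\|X\|\|Y\||\tr XY|+(d+4)\bigl(\|X\|^2\|\we^2Y\|+\|Y\|^2\|\we^2X\|\bigr).
\end{equation}
To see this, let $X',Y'$ be the leading rank one terms of the singular value decompositions of $X$ and $Y$, which we may assume nonzero. Then $\|X'Y'\|\|Y'X'\|=\|X\|\|Y\||\tr X'Y'|$. Both $XY-X'Y'$ and $YX-Y'X'$ have norm at most
$$e=\|X\|\frac{\|\we^2Y\|}{\|Y\|}+\|Y\|\frac{\|\we^2X\|}{\|X\|}\le2\|X\|\|Y\| .$$
So the left side of \eqref{e.trace} is at most $\|X\|\|Y\|(|\tr XY|+de+2e)+e^2$, which gives the inequality.

We apply it to the two halves $X,Y$ of the product $T_{n,a}=YX$. Fix $a_0$, and put $\lambda=\lambda_1(a_0)$ and $\gamma=\lambda_1(a_0)-\lambda_2(a_0)$. Let $0<\eps\le\gamma/20$. By \eqref{e.up}, there is a neighborhood $U$ of $a_0$, on which $|\lambda_1-\lambda|<\eps$, with the following property. Outside an event of exponentially small probability, for all $a\in U$,
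\begin{equation}\label{e.halves}
\|X\|,\|Y\|\le e^{(\lambda+\eps)n/2},\qquad \|\we^2X\|,\|\we^2Y\|\le e^{(2\lambda-\gamma+\eps)n/2}.
\end{equation}
In that case \eqref{e.trace} gives
\begin{equation}\label{e.trace2}
\|XY\|\|YX\|\le e^{(\lambda+\eps)n}|\tr XY|+Ce^{(2\lambda-\gamma/2+2\eps)n}.
\end{equation}

\begin{lemma}\label{l.rho}
For each $a$, almost surely $\frac1n\log\rho(T_{n,a})\to\lambda_1(a)$. Moreover, $\frac1n\E\log\rho(T_{n,a})\to\lambda_1(a)$ locally uniformly.
\end{lemma}

\begin{proof}
By \eqref{e.G}, $G(a,T_{n,a}y)-n\lambda_1(a)$ is a martingale with bounded increments. The product $XY$ has the same law as $YX$. So Azuma's inequality gives $\|XY\|,\|YX\|\ge e^{(\lambda-2\eps)n}$, except with a probability that is exponentially small uniformly in $a\in U$. When these bounds and \eqref{e.halves} hold and $n$ is large, \eqref{e.trace2} gives
$$\frac1{2d}e^{(\lambda-5\eps)n}\le\frac1d|\tr T_{n,a}|\le\rho(T_{n,a})\le e^{(\lambda+\eps)n}.$$
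Since $\frac1n\log\rho(T_{n,a})$ is bounded, both claims follow, the second by compactness.
\end{proof}

\subsection{A martingale argument}

For $k=1$, Deroin and Dujardin show that the vanishing of $\Theta$ bounds the average area of certain graphs, and then use compactness for analytic sets. We need such a statement along an arbitrary current. We obtain it by correcting the area so that it becomes a nonnegative martingale.

\begin{prop}\label{p.mart}
Let $S$ be a positive closed current of bidimension $(1,1)$ on an open set $U\subset\Lambda$. Then $\Theta\wedge S=0$ on $U$ if and only if $\Theta_w\wedge S=0$ on $U$ for every word $w$.
\end{prop}

\begin{proof}
Fix a smooth function $\chi\ge0$ with compact support in $U$, and consider the finite signed measure $\sigma=dd^c\chi\wedge S$. For every continuous plurisubharmonic $u$,
\begin{equation}\label{e.pos}
\int u\,d\sigma=\int\chi\,dd^cu\wedge S\ge0 .
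\end{equation}
It suffices to prove that $\int\lambda_1\,d\sigma=0$ if and only if $\int\log\rho(w_a)\,d\sigma=0$ for all $w$. The ``if'' part follows from Lemma \ref{l.rho}.

Suppose that $\int\lambda_1\,d\sigma=0$. For a holomorphic map $y:U\to\C^d\setminus\{0\}$ define
$$
h(y)=\int G(a,y(a))\,d\sigma(a)=\lim_{n\to\infty}\E\int\log|T_{n,a}y(a)|\,d\sigma(a).
$$
By \eqref{e.pos}, $h\ge0$. Fix a vector $y_0\ne0$ and put $y_n(a)=T_{n,a}y_0$. By \eqref{e.G}, $h(y_n)$ is a martingale. Being nonnegative, it converges almost surely.

For a word $W$ of length $l$ put
$$
\psi_W(a,[y])=G(a,W_ay)-G(a,y),\qquad \Delta_n=\int\psi_W(a,[y_n(a)])\,d\sigma(a).
$$
The function $\psi_W$ is continuous on $\Lambda\times\mathbb{CP}^{d-1}$, so $\Delta_n$ is bounded uniformly in $n$. The letters $\omega_{n+1},\dots,\omega_{n+l}$ spell $W$ with a fixed positive probability, independently of $\Delta_n$. When they do, $h(y_{n+l})-h(y_n)=\Delta_n$. Since $h(y_n)$ converges, $\Delta_n\to0$ in probability, and hence $\E\Delta_n\to0$. The law of $[y_n(a)]$ tends to $\nu_a$, so
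\begin{equation}\label{e.psi}
\iint\psi_W(a,x)\,d\nu_a(x)\,d\sigma(a)=0\qquad\text{for every word }W .
\end{equation}

Take $W=w^N$. By Lemma \ref{l.G},
$$\psi_{w^N}(a,[y])=\log\bigl(|w_a^Ny|/|y|\bigr)+O(1),$$
uniformly in $N$, $y$ and $a\in\supp\chi$. For each $a$ we have $\frac1N\log|w_a^Ny|\to\log\rho(w_a)$ for all $y$ outside a proper subspace, and this subspace is $\nu_a$-null. Divide \eqref{e.psi} by $N$ and use dominated convergence. We obtain $\int\log\rho(w_a)\,d\sigma=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.supp}]
Work in a coordinate ball $U$ with Euclidean K\"ahler form $\beta$. A positive current of bidegree $(k,k)$ vanishes exactly when its product with $\beta^{m-k}$ does. Apply Proposition \ref{p.mart} to
$$S=\Theta_{w_1}\wedge\dots\wedge\Theta_{w_i}\wedge\Theta^{k-i-1}\wedge\beta^{m-k},\qquad i=0,\dots,k-1 .$$
This exchanges the factors one at a time. We find that $\Theta^k=0$ on $U$ if and only if all products $\Theta_{w_1}\wedge\dots\wedge\Theta_{w_k}$ vanish on $U$, which is the first claim.

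In $SL(2,\C)$ we have $\log\rho(w_a)=g(\tr w_a)$, where $g$ is the Green function of $[-2,2]$. Put $\tau_i=\tr(w_i)_a$ and $\Sigma=\{d\tau_1\wedge\dots\wedge d\tau_k=0\}$. If $\Sigma=\Lambda$, then $\Theta_{w_1}\wedge\dots\wedge\Theta_{w_k}=0$, as one sees by smoothing $g$. Otherwise this current puts no mass on $\Sigma$. Off $\Sigma$ the $\tau_i$ are part of a coordinate system, and the current is the pullback of the product of $k$ equilibrium measures of $[-2,2]$. Its support is therefore the closure of $\{\tau_1,\dots,\tau_k\in[-2,2]\}\setminus\Sigma$. The second claim follows.
\end{proof}

\subsection{Group representations}

The following lemma is a form of Sullivan's theorem \cite{Su} that stable families of non-discrete groups are trivial. We include a direct proof.

\begin{lemma}\label{l.rigid}
Let $B$ be a ball in $\C^l$, let $a\in B$, and let $\cG$ be a group of holomorphic maps $B\to SL(2,\C)$. Assume that:
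\begin{itemize}
\item the values of $\cG$ at $a$ preserve no line and no pair of lines;
\item some $w\in\cG$ has constant trace $2\cos\theta$, with $\theta/\pi$ irrational;
\item for each $v\in\cG$, the function $\tr v$ is constant or omits $(-2,2)$.
\end{itemize}
Then all the functions $\tr v$, $v\in\cG$, are constant.
\end{lemma}

\begin{proof}
Let $\overline\cG$ be the closure of $\cG$ under locally uniform convergence. By Hurwitz's theorem, the third assumption holds for $\overline\cG$ as well. Let $\mathfrak g$ be the set of holomorphic maps $Y:B\to\mathfrak{sl}(2,\C)$ such that $e^{tY}\in\overline\cG$ for all real $t$. By the Lie product formulas for sums and commutators, $\mathfrak g$ is a real Lie algebra. It is invariant under conjugation by $\cG$.

If $Y\in\mathfrak g$ and $\det Y(a)$ is real and positive, then $\det Y$ is constant. Indeed, for small $t>0$ the function $\tr e^{tY}=2\cos(t\sqrt{\det Y})$ takes a value in $(-2,2)$ at $a$, so it is constant.

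Write $w=\cos\theta\,I+\sin\theta\,J$, so that $\tr J=0$ and $J^2=-I$. The powers of $w$ are dense in $\{e^{tJ}:t\in\R\}$, so $J\in\mathfrak g$. Put $\langle Y,Y'\rangle=-\frac12\tr YY'$, so that $\det Y=\langle Y,Y\rangle$.

Let $J_1,J_2$ be two conjugates of $J$ under $\cG$, and let $\phi=\langle J_1,J_2\rangle$. The element $J_3=\frac12[J_1,J_2]$ is orthogonal to $J_1$ and $J_2$, and $\det J_3=1-\phi^2$. Put $s=\operatorname{Re}\phi(a)$ and $Y=J_1+sJ_2+J_3\in\mathfrak g$. Then
$$\det Y=2+s^2+2s\phi-\phi^2,\qquad \det Y(a)=2+s^2+|\phi(a)|^2>0 .$$
So $\det Y$ is constant, and hence $\phi$ is constant.

By the first assumption, the adjoint action of the values of $\cG$ at $a$ is irreducible. So three conjugates of $J$ form a basis of $\mathfrak{sl}(2,\C)$ at $a$. Their Gram matrix is constant, so they form a basis at every point of $B$. The matrix of $\mathrm{Ad}\,v$ in this basis is determined by pairings of conjugates of $J$, and is therefore constant. Its trace is $(\tr v)^2-1$.
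\end{proof}

\begin{proof}[Proof of Theorem \ref{t.DD}]
For $k>r$ the set $\cE_k$ is empty. By Theorem \ref{t.supp}, it remains to show that $\cE_k\subset\overline{\cE_{k+1}}$ for $1\le k<r$.

Let $a\in\cE_k$, and let $\tau_1,\dots,\tau_k$ be the corresponding traces. They are part of a coordinate system near $a$. Consider the nearby points at which all $\tau_i$ lie in $(-2,2)$ and $\tau_1=2\cos\theta$ with $\theta/\pi$ irrational. In no neighborhood of $a$ are these points contained in a proper analytic subset. So, after an arbitrarily small move, we may assume that $a$ is such a point and that some $r$ traces have independent differentials at $a$.

Let $B$ be an arbitrarily small ball about $a$ in the submanifold $\{\tau_i=\tau_i(a),\ i\le k\}$. Since $r>k$, some trace is non-constant on $B$. The maps $b\mapsto\pm w_b$ on $B$ form a group, which satisfies the first two assumptions of Lemma \ref{l.rigid}. Hence the third one fails: some trace $\tau$ is non-constant on $B$ and takes a value in $(-2,2)$ there.

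The set $\tau(B)$ is open, and $\tau|_B$ has only countably many critical values. So there is $b\in B$ with $\tau(b)\in(-2,2)$ and $d(\tau|_B)\ne0$ at $b$. This point lies in $\cE_{k+1}$.
\end{proof}

\begin{remark}\label{r.mom}
Suppose that $(A2)$ is replaced by the condition that for each compact $K$ there is $s>0$ with $\E\sup_K\|A_a(\omega_1)\|^s<\infty$. The proofs of Lemma \ref{l.G} and of the ``only if'' part of Proposition \ref{p.mart} remain valid. So $\overline{\cE_1}=\overline{\cE_k}\subset\supp\Theta^k\subset\supp\Theta$ for $k\le r$. In the setting of \cite{DD}, where $\supp\Theta$ is shown to be the bifurcation locus $\overline{\cE_1}$, all these sets therefore coincide.
\end{remark}

\section{Existence of multiple resonances}\label{s.res}

The current $\Theta^k$ supplies parameters at which $k$ independent words are not proximal. Such a word has a cyclic shift of small norm, and cyclic shifts preserve the law of a random word. In $SL(2,\C)$ the norm of the shift is in fact polynomially bounded.

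\begin{lemma}\label{l.cyc}
Let $B_1,\dots,B_N\in SL(2,\C)$ have norms at most $M$, and suppose that $w=B_N\cdots B_1$ has spectral radius $1$. Then for some $i$,
$$\|B_i\cdots B_1B_N\cdots B_{i+1}\|\le CN^C,$$
where $C$ depends only on $M$.
\end{lemma}

\begin{proof}
Let $SL(2,\C)$ act on hyperbolic $3$-space, with base point $o$ such that $\dist(o,go)=2\log\|g\|$. By the Cayley--Hamilton identity, $\|w^2\|\le3\|w\|$. So the Gromov product of $w^{-1}o$ and $wo$ at $o$ is at least $\frac12\dist(o,wo)-\log3$. Let $z$ be the midpoint of $[w^{-1}o,o]$. Then $wz$ is the midpoint of $[o,wo]$, and since triangles are thin, $\dist(z,wz)=O(1)$.

The broken geodesic through the points $p_i=(B_i\cdots B_1)^{-1}o$ joins $o$ to $w^{-1}o$ and has length $O(N)$. By \cite[III.H.1.6]{BH}, it passes within $O(1+\log N)$ of $z$. Hence $\dist(p_i,wp_i)=O(1+\log N)$ for some $i$. This distance is twice the logarithm of the norm in the statement.
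\end{proof}

\begin{proof}[Proof of Theorem \ref{t.res}]
{\bf Stability.} By Theorem \ref{t.supp}, the functions $\frac1n\log\rho(T_{n,a})$ are pluriharmonic off $\supp\Theta$. They are locally uniformly bounded, hence equicontinuous there. By Lemma \ref{l.rho}, almost surely they converge to $\lambda_1$ on a countable dense set. So they converge to $\lambda_1$ at every point off $\supp\Theta$. Since $\rho(T)\le\|T\|$, Proposition \ref{p.upper} completes the proof.

\smallskip
{\bf No $(m+1)$-fold resonances.} Fix $a$ and $\eps$, and let $N$ be large. By Theorem \ref{t.finite}, one of the first $m+1$ blocks of length $N$ is not $\eps$-resonant. By Proposition \ref{p.upper}, none of them has norm above $e^{(\lambda_1(a)+\eps)N}$. Thus $\lambda^{(m+1)}(a)=\lambda_1(a)$.

\smallskip
{\bf Admissible pairs.} Let $U\subset\Lambda$ be open and relatively compact, and let $t\in\R$. Call $(U,t)$ \emph{admissible} if there are sets $Q_N$ of cyclic shifts, of bounded cardinality, such that a random word $w$ of length $N$ has the following property with probability tending to one:
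\begin{quote}
for every $a\in U$ at which $w_a$ is not proximal, some shift of $w$ from $Q_N$ has norm at most $e^{tN}$ at $a$.
\end{quote}

Every $a_0$ has a neighborhood $U$ such that $(U,t)$ is admissible for some $t<\inf_U\lambda_1$. Indeed, take $U$ as in \eqref{e.halves} with $\eps=\gamma/20$, and assume that \eqref{e.halves} holds. If $w_a=YX$ is not proximal, then
$$|\tr w_a|\le d\rho(w_a)=d\rho(\we^2w_a)^{1/2}\le de^{(2\lambda-\gamma+\eps)N/2}.$$
By \eqref{e.trace2}, $\min(\|XY\|,\|YX\|)\le Ce^{(\lambda-\gamma/5)N}$. So we can take $t=\lambda-\gamma/10$, with $Q_N$ consisting of two shifts.

For a family in $SL(2,\C)$, every pair $(U,t)$ with $t>0$ is admissible. Let $Q_N$ consist of the shifts by multiples of $\lceil\eps N\rceil$. A non-proximal matrix has spectral radius $1$, so Lemma \ref{l.cyc} applies. Moving the cut to the nearest such multiple gives a shift in $Q_N$ of norm at most $CN^CM^{2\eps N+2}$. This is below $e^{tN}$ if $\eps$ is small and $N$ is large.

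\smallskip
{\bf Multiple resonances and $G_\delta$-vanishing.} By the previous step and a countable covering, it suffices to prove the following. If $(U,t)$ is admissible, then almost surely $\lambda^{(k)}\le t$ on a residual subset of $U\cap\supp\Theta^k$.

Let $U'\subset U$ be a coordinate ball that meets $\supp\Theta^k$. Choose a test function $\chi\ge0$ in $U'$ with $\int\chi\,\Theta^k\wedge\beta^{m-k}>0$. Let $w_1,\dots,w_k$ be the first $k$ blocks of length $N$ in $\omega$, and put
$$
Z_N=N^{-k}\int\chi\,\Theta_{w_1}\wedge\dots\wedge\Theta_{w_k}\wedge\beta^{m-k}.
$$
By the Chern--Levine--Nirenberg inequality, $0\le Z_N\le C$. By independence, multilinearity and Lemma \ref{l.rho},
$$
\E Z_N=\int\chi\,\Bigl(dd^c\tfrac1N\E\log\rho(T_{N,a})\Bigr)^k\wedge\beta^{m-k}\ \longrightarrow\ \int\chi\,\Theta^k\wedge\beta^{m-k}>0 .
$$
So $\Prob(Z_N>0)\ge c>0$ for large $N$. If $Z_N>0$, then $U'$ contains a point $a$ of $\supp(\Theta_{w_1}\wedge\dots\wedge\Theta_{w_k})$. None of the matrices $(w_i)_a$ is proximal, and $a\in\supp\Theta^k$ by Theorem \ref{t.supp}.

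Hence, with probability at least $c/2$, there are $a\in U'\cap\supp\Theta^k$ and shifts of $w_1,\dots,w_k$ from $Q_N$ that all have norm at most $e^{tN}$ at $a$. Each choice of $k$ shifts preserves the joint law of the words. So with probability at least $c|Q_N|^{-k}/2$ the same holds for the unshifted words. Therefore the random variable
$$
\liminf_{N\to\infty}\ \inf_{a\in U'\cap\supp\Theta^k}\ \max_{1\le i\le k}\frac1N\log\|T_{((i-1)N,iN],a}\|
$$
is at most $t$ with positive probability. By $(A2)$, it does not change when finitely many letters are altered. By Kolmogorov's zero--one law, it is at most $t$ almost surely.

Let $U'$ run through a countable base. Almost surely, for every $l\in\N$ the open set
$$
\Bigl\{a\in U:\ \max_{1\le i\le k}\tfrac1N\log\|T_{((i-1)N,iN],a}\|<t+\tfrac1l\ \text{ for some }N\ge l\Bigr\}
$$
meets $U\cap\supp\Theta^k$ in a dense subset. On the intersection of these sets $\lambda^{(k)}\le t$. In $SL(2,\C)$ we let $t\downarrow0$ along a sequence and use that all norms are at least $1$.
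\end{proof}

\end{document}
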